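# A frequently hypercyclic Hilbert space operator $T$ such that $T\oplus T$ is not frequently hypercyclic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bayart and Grivaux asked in 2006 whether $T\oplus T$ is frequently hypercyclic whenever $T$ is. We show that the answer is no, even on Hilbert space. For every $d\ge1$ we construct an invertible, chaotic and mixing operator $T$ whose $d$-fold direct sum is frequently hypercyclic, while its $(d+1)$-fold direct sum is not even frequently supercyclic. The inverse of $T$ is not frequently supercyclic either. This settles the inverse problem for frequent hypercyclicity on Hilbert space; the previous counterexample acted on $\ell^1$.

## 1. Introduction

Let $T$ be a bounded operator on a separable Banach space $X$ over $\mathbb K=\mathbb R$ or $\mathbb C$. A vector $y$ is *hypercyclic* if $\{T^my:m\ge0\}$ is dense, and *supercyclic* if $\bigcup_{m\ge0}\mathbb KT^my$ is dense. It is *frequently hypercyclic*, respectively *frequently supercyclic*, if for every nonempty open set $U$ the set
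$$\{m\ge0:T^my\in U\},\qquad\text{respectively}\qquad\{m\ge0:\mathbb KT^my\cap U\ne\emptyset\},$$
has positive lower density. The operator has one of these properties if it has such a vector. Using upper density instead gives *$\mathcal U$-frequent hypercyclicity*.

The operator is *chaotic* if it is hypercyclic and has dense periodic vectors. It is *mixing* if, for all nonempty open $U,U'$, the set $T^mU$ meets $U'$ for all large $m$. Finite direct sums of a mixing operator, and its inverse if it has one, are mixing and hence hypercyclic. We write $T^{\oplus d}$ for the direct sum of $d$ copies of $T$.

Bayart and Grivaux [4, Question 4.9] asked:

> If $T$ is frequently hypercyclic, is $T\oplus T$ frequently hypercyclic?

The question is recorded as open in [10] and [5].

### Previous results

Grosse-Erdmann and Peris [12] proved that if $T$ is frequently hypercyclic, then $T\oplus T$ is hypercyclic. Ernst, Esser and Menet [9] proved that $T\oplus T$ is $\mathcal U$-frequently hypercyclic whenever $T$ is.

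The known negative results concern sums of *different* operators. Grivaux, Matheron and Menet [11] found an infinite $\ell^p$-sum of frequently hypercyclic operators that is not $\mathcal U$-frequently hypercyclic. Bayart, Grivaux, Matheron and Menet [5] found two frequently hypercyclic weighted shifts on $c_0$ whose direct sum is not $\mathcal U$-frequently hypercyclic. By [9], an upper density obstruction of this kind cannot apply to $T\oplus T$.

The question whether frequent hypercyclicity passes to inverses also goes back to [4]. Bayart and Ruzsa [7] showed that the inverse is always $\mathcal U$-frequently hypercyclic. Menet [15] gave a counterexample on $\ell^1$ and noted that his construction is restricted to that space. Alves, Botelho and Fávaro [3] deduced a counterexample for frequent supercyclicity on $\ell^1\oplus\mathbb C$.

### The new result

**Theorem.** *Let $X$ be a separable real or complex Banach space containing a complemented infinite-dimensional subspace with a symmetric basis, and let $d\ge1$. There is an invertible operator $T$ on $X$ with the following properties.*

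**(a)** *$T$ is chaotic and mixing, and $T^{\oplus d}$ is frequently hypercyclic.*

**(b)** *If $y_0,\dots,y_d$ are frequently supercyclic vectors for $T$, then $(y_0,\dots,y_d)$ is not supercyclic for $T^{\oplus(d+1)}$. In particular, $T^{\oplus(d+1)}$ is not frequently supercyclic, and so not frequently hypercyclic.*

**(c)** *$T^{-1}$ is not frequently supercyclic, and so not frequently hypercyclic.*

The theorem applies to Hilbert space, to $\ell^p$ and $L^p[0,1]$ for $1\le p<\infty$, to $c_0$ and to $C[0,1]$. The case $d=1$ answers the question of Bayart and Grivaux.

The case $d=2$ shows that frequent hypercyclicity of $T\oplus T$ does not pass to $T\oplus T\oplus T$. This contradicts the main claim of [13]. The argument there infers, from $T^{b_j}x\to x'$, that for one fixed $j$ every visit time of $T^{b_j}x$ to an open set is a visit time of $x'$. That would require the convergence to be uniform along the orbit.

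### The method and its sources

We use an elementary bound resembling the cross-term estimate in the proof of Theorem A of Abbar and Kuznetsova [2], which develops [1]; compare also [7]. For translations on a weighted space, the piece of a vector responsible for one return is still present at every other return, and must fit under the translated weight. On $\mathbb Z$ this reads
$$|f(i)|\,w(i+m)\le C\qquad\text{for all }i\text{ and all return times }m.$$
In [2], such estimates lead from one vector with a dense set of scaled translates to $N$-tuples with the same property.

We design a weight for which the same estimate, along any set of positive *lower* density, forces $f$ to decay exponentially. We then embed this weighted translation in an operator $T$ with a prescribed frequently hypercyclic vector $x$. For $d=1$, every frequently hypercyclic vector then behaves like $f(T)x$ with $f$ analytic near the unit circle, up to an almost periodic error. Any two such vectors are tied together by the identity $g(T)f(T)x=f(T)g(T)x$.

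Three other known ideas are used. Prescribing an orbit by a triangular change of basis is Read's technique [16]. Commutativity as an obstruction for $T\oplus T$ comes from De la Rosa and Read [8] and Bayart and Matheron [6]. Weakly coupled cyclic blocks, on which orbits are large for most of a period, come from Menet [14]; see also [11]. The proof below does not rely on any result from these papers.

### Conventions

Logarithms are in base $2$, and intervals are intervals of integers. A nonnegative function $F$ of an integer variable is *moderate* if
$$F(m)\le 2^{C\log^2(|m|+2)}$$
for some $C$. It is *subexponential* if $F(m)=O(2^{\gamma|m|})$ for every $\gamma>0$. Functions of polynomial growth are moderate. Sums and products of moderate functions are moderate, and moderate functions are subexponential.

Let $\mathcal A$ be the set of $f:\mathbb Z\to\mathbb K$ such that $|f(i)|=O(\theta^{|i|})$ for some $\theta\in(0,1)$. For $f\in\mathcal A$, the function $\hat f(\zeta)=\sum_i f(i)\zeta^i$ is holomorphic in an annulus around the unit circle. Hence $\mathcal A$ is a commutative integral domain under convolution.

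Let $\mathrm{LP}$ be the closure of the periodic sequences in $\ell^\infty(\mathbb Z)$. It is a translation-invariant closed linear subspace.

## 2. A rigid weight

Let $(L_s)_{s\ge1}$ be the nondecreasing sequence in which each integer $L\ge1$ occurs exactly $\nu(L)=\lceil L^{\log L}\rceil$ times. Put
$$t_1=0,\qquad t_{s+1}=t_s+2L_s,\qquad c_s=t_s+L_s,\qquad I_s=[t_s,t_{s+1}).$$
The intervals $I_s$ partition $[0,\infty)$.

Let $\tau(L)=\sum_{1\le l\le L}2l\,\nu(l)$. Then
$$2L^{1+\log L}\le\tau(L)\le4L^{2+\log L},\qquad\text{and hence}\qquad\tau(2L)\ge2L\,\tau(L).\tag{1}$$
In particular, $\tau$ is moderate. If $n\in I_s$, then
$$\tau(L_s-1)\le n<\tau(L_s)\qquad\text{and}\qquad s\le n+1.\tag{2}$$
Thus $L_s=o(n)$ as $n\to\infty$ with $n\in I_s$.

Define
$$w(n)=\begin{cases}2^{\sqrt{|n|}},&n<0,\\[2pt] \max\{1/L_s,\ 2^{|n-c_s|-L_s/16}\},&n\in I_s.\end{cases}$$
On $I_s$ the weight is small near the centre and exponentially large near the ends. It is subexponential, because $w\le2^{L_s}$ on $I_s$. We have $w(0)=2^{15/16}$. Since $L_{s+1}-L_s\in\{0,1\}$, we also have
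$$1/4\le w(n+1)/w(n)\le4\qquad(n\in\mathbb Z).\tag{3}$$

**Lemma 1.** *Let $f:\mathbb Z\to\mathbb K$ and $\varepsilon\in\{1,-1\}$. Let $A\subset[0,\infty)$ have positive lower density, and let $F$ be moderate. Suppose that*
$$|f(i)|\,w(i+\varepsilon m)\le F(m)\qquad(m\in A,\ |i|\le m/2).$$
*Then $f\in\mathcal A$. If $\varepsilon=-1$, then $f=0$.*

*Proof.* We may take $F(m)=2^{C\log^2(m+2)}$ with $C>0$. If $\varepsilon=-1$, fix $i$ and let $m\to\infty$ in $A$. Since $F(m)2^{-\sqrt{m-i}}\to0$, we get $f(i)=0$.

Now let $\varepsilon=1$. We may assume that $f(i_0)\ne0$ for some $i_0$. Consider $i$ with $h=|i-i_0|$ large.

By (1), $\tau(2h)/\tau(4h)\to0$. Since $A$ has positive lower density, for every large $h$ there is $m\in A$ with
$$\tau(2h)\le m+i_0<\tau(4h).$$
By (2), $m+i_0\in I_s$ for some $s$ with $2h<L_s\le4h$. By (1), we have $m\ge2\max(|i|,|i_0|)$ for large $h$, and $\log F(m)=O(\log^4h)=o(h)$.

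The hypothesis at $i_0$ gives
$$|m+i_0-c_s|\le L_s/16+o(h)\le h/4+o(h).$$
Therefore
$$3h/4-o(h)\le|m+i-c_s|\le5h/4+o(h).$$
For large $h$ the upper bound is less than $L_s$, so $m+i\in I_s$. The lower bound then gives $w(m+i)\ge2^{h/2-o(h)}$. The hypothesis at $i$ yields $|f(i)|\le2^{-h/2+o(h)}$. ∎

## 3. The operator

Write $X=Y\oplus Z$, where $Y$ has a symmetric basis and $Z$ may be zero. After an equivalent renorming, we may assume the following:

- $\|y+z\|=\|y\|+\|z\|$ for $y\in Y$ and $z\in Z$;
- the basis of $Y$ is normalized and $1$-unconditional;
- permutations of the basis act isometrically.

Throughout, the index $\alpha$ runs over $1,\dots,d$.

Put $\rho(n)=w(n)+|n|+1$, which is subexponential. Choose integers $1=N_0<N_1<N_2<\cdots$ so that, with $\eta_k=100^{-N_k}$,
$$d\,k\,2^{1-N_k}\bigl(\rho(N_k)+\rho(-N_k)\bigr)\le\eta_{k-1}\qquad(k\ge1).\tag{4}$$
Note that $k\le N_k$. Let $J_k=[-N_k,N_k)$, and let $[j]_k$ be the representative of $j$ modulo $2N_k$ in $J_k$. Then $|[j]_k|\le\min(|j|,N_k)$.

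### 3.1. An algebraic translation

Let $V$ be the algebraic direct sum of $Z$ and the vector space with basis
$$x_n^\alpha\quad(n\in\mathbb Z),\qquad u_{k,j}^\alpha\quad(k\ge1,\ j\in J_k).$$
Define a linear bijection $T$ of $V$ by
$$T|_Z=\mathrm{id},\qquad Tx_n^\alpha=x_{n+1}^\alpha,\qquad Tu_{k,j}^\alpha=u_{k,[j+1]_k}^\alpha.$$
Put
$$P_0=Z,\qquad P_k=Z+\operatorname{span}\{u_{l,j}^\alpha:l\le k\},\qquad P=\bigcup_kP_k.$$
Each $P_k$ is invariant under $T^{\pm1}$. On $P_k$ we have $T^{\Pi_k}=\mathrm{id}$, where $\Pi_k=2N_1\cdots N_k$.

Fix a countable dense subset $Z_0$ of $Z$. Let $Q\subset P$ consist of the sums of an element of $Z_0$ and a finite combination of the $u_{k,j}^\alpha$ with rational coefficients (Gaussian rational in the complex case). Choose a sequence
$$q_k=(q_k^1,\dots,q_k^d)\in P_k^d\qquad(k\ge1)$$
in which every element of $Q^d$ occurs. To obtain one, enumerate $Q^d$ and insert zero tuples where needed.

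### 3.2. The norm

Let $r_1<r_2<\cdots$ be positive integers with $2^{r_k}\ge N_k+2$. Further conditions are imposed in (7). The sets
$$S_k=\{s\ge1:s\equiv2^{r_k}\pmod{2^{r_k+1}}\}$$
are pairwise disjoint and consist of even integers. Define
$$\phi_n^\alpha=\begin{cases}T^{n-c_s}q_k^\alpha,&\text{if }n\in I_s\text{ and }s\in S_k,\\ 0,&\text{for all other }n\in\mathbb Z,\end{cases}$$
and
$$e_n^\alpha=x_n^\alpha-\phi_n^\alpha\quad(n\in\mathbb Z),\qquad b_{k,j}^\alpha=u_{k,j}^\alpha-x_j^\alpha\quad(k\ge1,\ j\in J_k).$$

This change of basis is triangular. To see this, put
$$V_0=Z,\qquad W_k=P_{k-1}+\operatorname{span}\{x_n^\alpha:|n|\le N_k\},\qquad V_k=W_k+P_k.$$
Then $V_0\subset W_1\subset V_1\subset W_2\subset\cdots$, and the union is $V$.

If $n\le N_k$, $n\in I_s$ and $s\in S_l$, then $2^{r_l}\le s\le N_k+1$ by (2), so $l<k$. Thus, for $|n|\le N_k$, the vector $\phi_n^\alpha$ belongs to $P_{k-1}$ and does not depend on $r_k,r_{k+1},\dots$. Hence $e_n^\alpha\equiv x_n^\alpha$ modulo $V_{k-1}$ for these $n$. Also $b_{k,j}^\alpha\equiv u_{k,j}^\alpha$ modulo $W_k$.

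By induction, the $e_n^\alpha$ and $b_{k,j}^\alpha$ form a basis of a complement of $Z$ in $V$, and
$$W_k=Z\oplus\operatorname{span}\{e_n^\alpha,\ b_{l,j}^\alpha:|n|\le N_k,\ l<k\},\qquad V_k=W_k\oplus\operatorname{span}\{b_{k,j}^\alpha:j\in J_k\}.\tag{5}$$

Identify the countable family of vectors $e_n^\alpha/w(n)$ and $k2^{-|j|}b_{k,j}^\alpha$ bijectively with the basis of $Y$. This makes $V$ a dense subspace of $X$. By symmetry, the resulting norm on $V$ does not depend on the bijection.

Let $a_n^\alpha,\beta_{k,j}^\alpha\in X^*$ be the coordinate functionals of $e_n^\alpha,b_{k,j}^\alpha$, extended by zero on $Z$. Then
$$\|e_n^\alpha\|=\|a_n^\alpha\|^{-1}=w(n),\qquad\|b_{k,j}^\alpha\|=\|\beta_{k,j}^\alpha\|^{-1}=2^{|j|}/k.\tag{6}$$

By (5), the norm on $V_k$ does not depend on $r_k,r_{k+1},\dots$. Neither does the finite number
$$M_k=\max\{\|T^mq_k^\alpha\|:m\in\mathbb Z,\ 1\le\alpha\le d\}.$$
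Moreover, $\sum_s2^{-15L_s/16}=\sum_L\nu(L)2^{-15L/16}<\infty$. We can therefore choose the $r_k$ successively so that, in addition,
$$2^{r_k}\ge M_k,\qquad6dM_k\sum_{s\ge2^{r_k}}2^{-15L_s/16}\le\eta_k.\tag{7}$$
All parameters are now fixed.

If $n\in I_s$ and $s\in S_k$, then $M_k\le s\le n+1$. Consequently
$$\|T^m\phi_n^\alpha\|\le|n|+1,\qquad\|x_n^\alpha\|\le\rho(n)\qquad(m,n\in\mathbb Z).\tag{8}$$

### 3.3. Boundedness

**Lemma 2.** *The map $T$ extends to an invertible operator on $X$ with $\|T^{\pm1}\|\le5$. Moreover,*
$$\bigl\|\beta_{k,[j+m]_k}^\alpha T^m-\beta_{k,j}^\alpha\bigr\|\le7\cdot2^{-N_k}\qquad(j\in J_k,\ |m|\le2N_k).\tag{9}$$

*Proof.* Define $D$ by
$$D|_Z=\mathrm{id},\qquad De_n^\alpha=e_{n+1}^\alpha,\qquad Db_{k,j}^\alpha=b_{k,[j+1]_k}^\alpha.$$
On $Y$ this is a weighted permutation of the basis. By (3) and (6), $\|D^{\pm1}\|\le4$.

Put $K=T-D$ on $V$. It vanishes on $Z$ and on $b_{k,j}^\alpha$ for $j<N_k-1$. On the remaining basis vectors,
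$$Kb_{k,N_k-1}^\alpha=x_{-N_k}^\alpha-x_{N_k}^\alpha,\qquad Ke_n^\alpha=\phi_{n+1}^\alpha-T\phi_n^\alpha.$$
The last expression vanishes unless $n=t_s-1$ or $n=t_{s+1}-1$ for some $s\in\bigcup_kS_k$. For such $s$, the integers $s\pm1$ are odd, so $\phi^\alpha$ vanishes on $I_{s\pm1}$. Thus $K=\sum_{k\ge1}(K_k'+K_k'')$ on $V$, where
$$K_k'y=\sum_\alpha\beta_{k,N_k-1}^\alpha(y)\,\bigl(x_{-N_k}^\alpha-x_{N_k}^\alpha\bigr),$$
$$K_k''y=\sum_\alpha\sum_{s\in S_k}\Bigl(a_{t_s-1}^\alpha(y)\,T^{-L_s}q_k^\alpha-a_{t_{s+1}-1}^\alpha(y)\,T^{L_s}q_k^\alpha\Bigr).$$

By (4), (6) and (8), $\|K_k'\|\le\eta_{k-1}$. Since
$$w(t_s-1)\ge\tfrac14\,2^{15L_s/16}\qquad\text{and}\qquad w(t_{s+1}-1)\ge\tfrac12\,2^{15L_s/16},$$
condition (7) gives $\|K_k''\|\le\eta_k$. Hence $\|K\|\le2/99<1/20$, and $\|T\|\le5$. The Neumann series shows that $T=D+K$ is invertible, with $\|T^{-1}\|\le4/(1-4/20)=5$.

The range of $K_l'$ for $l\le k$, and the range of $K_l''$ for $l<k$, are finite-dimensional subspaces of $W_k$. By (5), $\beta_{k,j}^\alpha$ vanishes on $W_k$. Therefore
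$$\|\beta_{k,j}^\alpha K\|\le2k\sum_{l\ge k}\eta_l\le3k\eta_k\qquad(j\in J_k).$$
For every $l\in\mathbb Z$, the definition of $D$ gives
$$\beta_{k,[j+l+1]_k}^\alpha T^{l+1}-\beta_{k,[j+l]_k}^\alpha T^l=\beta_{k,[j+l+1]_k}^\alpha KT^l.$$
Telescoping between $0$ and $m$ bounds the left side of (9) by
$$2N_k\cdot3k\eta_k\cdot5^{2N_k}\le6N_k^2\,4^{-N_k}\le7\cdot2^{-N_k}.\qquad∎$$

## 4. Proof of (a)

**Periodic vectors are dense.** For fixed $j$ and large $k$,
$$\|u_{k,j}^\alpha-x_j^\alpha\|=2^{|j|}/k\longrightarrow0.$$
So the closure of $P$ contains $V$. Hence $P$ and $Q$ are dense in $X$, and $(q_k)$ is dense in $X^d$.

**The vector $(x_0^1,\dots,x_0^d)$ is frequently hypercyclic for $T^{\oplus d}$.** Fix $k$ and put
$$G_k=\{c_s+l\Pi_k:s\in S_k,\ l\in\mathbb Z,\ 0\le l\Pi_k\le L_s/32\}.$$
For $n\in G_k\cap I_s$ we have $\phi_n^\alpha=q_k^\alpha$, so
$$\|T^nx_0^\alpha-q_k^\alpha\|=w(n)\le\max\{1/L_s,\,2^{-L_s/32}\}.$$
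This tends to $0$ as $n\to\infty$ in $G_k$. It remains to check that $G_k$ has positive lower density.

Each $s\in S_k$ contributes at least $L_s/(32\Pi_k)$ points to $G_k$. Let $\Delta=2^{r_k+1}$. Send each $s'\ge1$ to the least element of $S_k$ that is at least $s'$. This map is at most $\Delta$-to-one, increases $s'$ by less than $\Delta$, and does not decrease $L_{s'}$. So for $n\in I_s$ with $s>\Delta$,
$$\#(G_k\cap[0,n])\ \ge\sum_{s'\in S_k,\ s'<s}\frac{L_{s'}}{32\Pi_k}\ \ge\sum_{s'\le s-\Delta}\frac{L_{s'}}{32\Pi_k\Delta}\ \ge\ \frac{n-2\Delta L_s}{64\Pi_k\Delta}.$$
Since $L_s=o(n)$, the lower density of $G_k$ is positive.

**The operator is mixing.** Let $q\in Q$, and choose $k$ with $q=q_k^1$. Write a large integer $m$ as $2L+\kappa$ with $\kappa\in\{0,1\}$. Since $\nu(L)\to\infty$, there is $s\in S_k$ with $L_{s-1}=L_s=L_{s+1}=L$. Put $v_m=x_{c_s}^1$.

We have $\phi_{c_s}^1=q$. Also $c_s\pm m=c_{s\pm1}\pm\kappa$ lies in $I_{s\pm1}$, where $\phi^1$ vanishes. Thus each of $\|v_m-q\|$, $\|T^mv_m\|$ and $\|T^{-m}v_m\|$ is at most $\max\{1/L,2^{1-L/16}\}$, which tends to $0$.

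Given another $q'\in Q$, choose $v_m'$ in the same way. Then
$$v_m+T^{-m}v_m'\to q,\qquad T^m(v_m+T^{-m}v_m')\to q'.$$
Since $Q$ is dense, $T$ is mixing. This proves (a). ∎

## 5. A functional of moderate growth

Put $\xi=a_0^1$ and $\sigma^\alpha(n)=\xi(x_n^\alpha)$. Since $\|\xi\|\le1$ and $|\xi(e_n^\alpha)|\le1$, estimate (8) gives
$$|\sigma^\alpha(n)|\le|n|+2.\tag{10}$$
Since $\xi$ vanishes on every $b_{k,j}^\alpha$, we have $\xi(u_{k,j}^\alpha)=\sigma^\alpha(j)$ for $j\in J_k$. Hence, for all $m\in\mathbb Z$,
$$\begin{aligned}\xi(T^me_n^\alpha)&=\sigma^\alpha(m+n)-\xi(T^m\phi_n^\alpha),\\ \xi(T^mb_{k,j}^\alpha)&=\sigma^\alpha([m+j]_k)-\sigma^\alpha(m+j).\end{aligned}\tag{11}$$

**Lemma 3.** *The function $m\mapsto\|\xi T^m\|$ is moderate on $\mathbb Z$.*

*Proof.* Let $\mu=|m|\ge1$. Since $\xi T^m$ vanishes on $Z$, (6) gives
$$\|\xi T^m\|\le\sum_{\alpha,k,j}k2^{-|j|}\,|\xi(T^mb_{k,j}^\alpha)|+\sum_{\alpha,n}\frac{|\xi(T^me_n^\alpha)|}{w(n)}.$$
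We estimate both sums for a fixed $\alpha$.

By (11), a term of the first sum vanishes unless $m+j\notin J_k$. In that case $k\le N_k\le|j|+\mu$. By (10), the first sum is at most
$$\sum_{j\in\mathbb Z}2^{-|j|}(|j|+\mu)^2\cdot2(|j|+\mu+2)=O(\mu^3).$$

In the second sum, $|\xi(T^me_n^\alpha)|\le2|n|+\mu+3$ by (8), (10) and (11). We split the sum into three ranges.

*Range $n<-\mu$.* Here $T^me_n^\alpha=e_{n+m}^\alpha$ with $n+m<0$, so the term vanishes.

*Range $-\mu\le n<\tau(2\mu)$.* Here $w(n)\ge1/(2\mu)$. These terms contribute at most
$$2\mu\,\bigl(\mu+\tau(2\mu)\bigr)\bigl(2\tau(2\mu)+\mu+3\bigr),$$
which is moderate by (1).

*Range $n\ge\tau(2\mu)$.* Here $n\in I_s$ with $L_s>2\mu$. If $n+m\in I_s$, then $T^me_n^\alpha=e_{n+m}^\alpha$ and $n+m\ne0$, so the term vanishes. Otherwise $|n-c_s|\ge L_s-\mu\ge L_s/2$, so $w(n)\ge2^{7L_s/16}$. By (2), these terms contribute at most
$$\sum_{L\ge1}\tau(L)\bigl(2\tau(L)+\mu+3\bigr)2^{-7L/16}=O(\mu).\qquad∎$$

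For $\varepsilon\in\{1,-1\}$, call $y\in X$ *$\varepsilon$-tame* if there are a set $A\subset[0,\infty)$ of positive lower density and a moderate function $F$ such that
$$\|T^{\varepsilon m}y\|\le F(m)\qquad(m\in A).$$

**Corollary 4.** *Every frequently supercyclic vector $y$ for $T^\varepsilon$ is $\varepsilon$-tame.*

*Proof.* The open set $U=\{v:\|v\|<2|\xi(v)|\}$ contains $e_0^1$. If $\lambda T^{\varepsilon m}y\in U$, then $\lambda\ne0$ and
$$\|T^{\varepsilon m}y\|<2|\xi(T^{\varepsilon m}y)|\le2\|\xi T^{\varepsilon m}\|\,\|y\|.$$
Now apply Lemma 3. ∎

## 6. The structure of tame vectors

**Proposition 5.** *Let $y$ be $\varepsilon$-tame. There are $f^1,\dots,f^d\in\mathcal A$ and $R\in\mathrm{LP}$ such that*
$$\xi(T^my)=\sum_{\alpha=1}^d\sum_{i\in\mathbb Z}f^\alpha(i)\,\sigma^\alpha(m+i)+R(m)\qquad(m\in\mathbb Z).\tag{12}$$
*If $\varepsilon=-1$, this holds with all $f^\alpha=0$.*

*Proof.* Let $A$ and $F$ witness tameness. We may assume that $F$ is nondecreasing. In Steps 1 and 2 we fix $\alpha$ and omit it from the notation.

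**Step 1: the cyclic coordinates are exponentially small.** We claim that there are $C>0$ and $\theta\in(0,1)$ such that
$$|\beta_{k,j}(T^my)|\le C\theta^{N_k}\qquad(k\ge1,\ j\in J_k,\ |m|\le2N_k).\tag{13}$$

Choose $\delta>0$ such that $\#(A\cap[0,2N_k))>2\delta N_k+1$ for all large $k$. Fix such a $k$, and fix $j\in J_k$. The residues $[j+\varepsilon m]_k$ with $m\in A\cap[0,2N_k)$ are distinct. So for one such $m$, the residue $j'=[j+\varepsilon m]_k$ satisfies $|j'|>\delta N_k$. By (9) and (6),
$$\begin{aligned}|\beta_{k,j}(y)|&\le|\beta_{k,j'}(T^{\varepsilon m}y)|+7\cdot2^{-N_k}\|y\|\\ &\le N_k2^{-\delta N_k}F(2N_k)+7\cdot2^{-N_k}\|y\|.\end{aligned}$$
Since $F$ is subexponential, this proves (13) for $m=0$, after enlarging $C$ to cover the finitely many remaining $k$. A second application of (9) gives (13) for all $|m|\le2N_k$.

From now on, put $\beta_{k,n}=0$ when $n\notin J_k$. Then $\beta_{k,n}\ne0$ implies $N_k\ge|n|$. So (13) gives
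$$\sum_k|\beta_{k,n}(T^my)|\le C'\theta^{|n|}\qquad\text{whenever }|m|\le2|n|,\tag{14}$$
where $C'=C/(1-\theta)$.

**Step 2: the remaining coordinates follow a translation.** Let $\pi_n$ be the linear functional on $V$ that gives the coefficient of $x_n$ in the original basis and vanishes on $P$. We do not claim that it is continuous. Evaluating on $Z$ and on the new basis shows that
$$\pi_n=a_n-\sum_k\beta_{k,n}\qquad\text{on }V.$$
Clearly $\pi_{i+m}T^m=\pi_i$. Therefore, for all $i,m\in\mathbb Z$, the identity
$$a_{i+m}T^m-a_i=\sum_k\bigl(\beta_{k,i+m}T^m-\beta_{k,i}\bigr)\tag{15}$$
holds on $V$. When $N_k>|i|+|m|$, the $k$-th term on the right has norm at most $7\cdot2^{-N_k}$, by (9). The series thus converges in $X^*$, and (15) holds on all of $X$.

Define
$$f(i)=a_i(y)-\sum_k\beta_{k,i}(y).\tag{16}$$
The series converges absolutely by (14) with $m=0$.

Suppose that $|i|\le|m|/2$. Then $|m|\le2|i+m|$, so (15) and (14) give
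$$|a_{i+m}(T^my)-f(i)|=\Bigl|\sum_k\beta_{k,i+m}(T^my)\Bigr|\le C'\theta^{|i+m|}.$$
Since $w$ is subexponential, $C''=C'\sup_nw(n)\theta^{|n|}$ is finite. Multiplying by $w(i+m)$ and using (6), we obtain the cross-term estimate
$$|f(i)|\,w(i+m)\le\|T^my\|+C''\qquad(|i|\le|m|/2).$$

Lemma 1, applied with $F+C''$, shows that $f\in\mathcal A$, and that $f=0$ if $\varepsilon=-1$. By (16) and (14), the sequence $(a_i(y))_{i\in\mathbb Z}$ also belongs to $\mathcal A$.

**Step 3: the expansion.** Restore the index $\alpha$. For some $z\in Z$ we have the unconditionally convergent expansion
$$y=z+\sum_{\alpha,n}a_n^\alpha(y)\,e_n^\alpha+\sum_{\alpha,k,j}\beta_{k,j}^\alpha(y)\,b_{k,j}^\alpha.$$
Apply $\xi T^m$ and use (11). The four resulting series converge absolutely, by (8), (10), (13) and the exponential decay of $a_n^\alpha(y)$. Regrouping them by means of (16) gives (12), with
$$R(m)=\sum_{\alpha,k,j}\beta_{k,j}^\alpha(y)\,\sigma^\alpha([m+j]_k)-\sum_{\alpha,n}a_n^\alpha(y)\,\xi(T^m\phi_n^\alpha).$$

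Every term here is a periodic function of $m$. Taking $C$ and $\theta$ common to all $\alpha$, the sum of the supremum norms of the terms is at most
$$d\sum_k2N_k\,C\theta^{N_k}(N_k+2)+\sum_{\alpha,n}|a_n^\alpha(y)|\,(|n|+1)<\infty.$$
Hence $R\in\mathrm{LP}$. ∎

## 7. Proof of (b) and (c)

**Lemma 6.** *Let $S$ be a hypercyclic operator on a Banach space, and let $\Phi$ be a nonzero continuous linear functional. Suppose that $\Phi(S^my)=R(m)$ for all $m\ge0$, where $R\in\mathrm{LP}$. Then $y$ is not supercyclic for $S$.*

*Proof.* There is $N\ge1$ such that
$$\|R\|_\infty\le2\max_{0\le l<N}|R(m+l)|\qquad(m\in\mathbb Z).$$
This is trivial if $R=0$. Otherwise, take $N$ to be a period of a periodic sequence within distance $\|R\|_\infty/4$ of $R$.

It follows that every vector $v=\lambda S^my$ satisfies
$$|\Phi(S^nv)|\le2\max_{0\le l<N}|\Phi(S^lv)|\qquad\text{for all }n\ge0.$$
These inequalities define a closed set of vectors $v$. That set contains no hypercyclic vector, since $\Phi$ is unbounded on a dense orbit. So it is not the whole space. ∎

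**Proof of (c).** Suppose that $y$ is frequently supercyclic for $T^{-1}$. By Corollary 4 and Proposition 5, the sequence $m\mapsto\xi(T^{-m}y)$ belongs to $\mathrm{LP}$. The operator $T^{-1}$ is mixing, hence hypercyclic. By Lemma 6, $y$ is not supercyclic for $T^{-1}$, which is a contradiction. ∎

For $g\in\mathcal A$, Lemma 3 shows that the series
$$\xi_g=\sum_{l\in\mathbb Z}g(l)\,\xi T^l$$
converges absolutely in $X^*$.

**Lemma 7.** *If $g\in\mathcal A$ is nonzero, then $\xi_g\ne0$.*

*Proof.* The function $\hat g$ has finitely many zeros on the unit circle. Choose $N\ge1$ such that $\zeta^N=1$ for each of these zeros that is a root of unity.

Suppose that $\xi_g=0$, and let $q\in P$. The periodic sequence $\xi(T^mq)$ is a finite sum $\sum_\zeta\gamma_\zeta\zeta^m$ over distinct roots of unity, with complex coefficients. For every $m$,
$$0=\xi_g(T^mq)=\sum_\zeta\gamma_\zeta\,\hat g(\zeta)\,\zeta^m.$$
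Thus $\gamma_\zeta\ne0$ implies $\hat g(\zeta)=0$, and hence $\zeta^N=1$. It follows that $\xi(T^Nq)=\xi(q)$.

Since $P$ is dense, $\xi T^N=\xi$. Then $\xi$ is bounded on every orbit of $T$. This is impossible, because $\xi\neq0$ and $T$ is hypercyclic. ∎

**Proof of (b).** Let $y_0,\dots,y_d$ be frequently supercyclic for $T$. By Corollary 4 they are $1$-tame. For $0\le p\le d$, let $f_p^\alpha$ and $R_p$ be given by Proposition 5 for $y_p$.

The $d+1$ vectors $(f_p^1,\dots,f_p^d)\in\mathcal A^d$ are linearly dependent over the fraction field of $\mathcal A$. Clearing denominators gives $g_0,\dots,g_d\in\mathcal A$, not all zero, such that
$$\sum_{p=0}^dg_p*f_p^\alpha=0\qquad(1\le\alpha\le d).$$
Define
$$\Phi(v_0,\dots,v_d)=\sum_{p=0}^d\xi_{g_p}(v_p).$$
By Lemma 7, this is a nonzero continuous linear functional on $X^{d+1}$. By (12),
$$\Phi(T^my_0,\dots,T^my_d)=\sum_{\alpha,n}\Bigl(\sum_pg_p*f_p^\alpha\Bigr)(n)\,\sigma^\alpha(m+n)+\sum_{p,l}g_p(l)\,R_p(m+l).$$
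The rearrangement is justified by (10) and the exponential decay of $g_p$ and $f_p^\alpha$.

The first sum vanishes. The second, as a function of $m$, is an absolutely convergent series in $\mathrm{LP}$. The operator $T^{\oplus(d+1)}$ is mixing, hence hypercyclic. By Lemma 6, $(y_0,\dots,y_d)$ is not supercyclic for $T^{\oplus(d+1)}$.

Finally, a frequently supercyclic vector for $T^{\oplus(d+1)}$ would be supercyclic, and each of its coordinates would be frequently supercyclic for $T$. So no such vector exists. This proves (b) and completes the proof of the Theorem. ∎
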